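\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\mz}{\setminus\{0\}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Singular sets of 3D stationary Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every very weak solution of the 3D stationary Navier-Stokes equations in weak $L^3$, however large, is smooth outside a finite set and is bounded by a multiple of the inverse distance to the union of this set and the boundary. This follows from a partial regularity theorem for solutions that are only square integrable. As a consequence, the regularity problem in weak $L^3$ is equivalent to the force-free case of \v{S}ver\'ak's conjecture on Landau solutions. In dimension four, all very weak solutions in weak $L^4$ are smooth.

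{\it Keywords}: stationary Navier-Stokes equations, very weak solution, partial regularity, point singularity, Landau solution.
\end{abstract}

\section{Introduction}

Let $\Om$ be an open subset of $\R^3$. We study the singular sets of solutions of
\begin{equation}\label{NS}
-\Delta u+\div(u\otimes u)+\nb p=\div F,\qquad \div u=0\qquad\text{in }\Om .
\end{equation}
A divergence-free field $u\in L^2_{loc}(\Om)$ is a {\it very weak solution} if
\begin{equation}
\int u\cdot\Delta\varphi+(u\otimes u-F):\nb\varphi=0
\end{equation}
for all divergence-free $\varphi\in C_c^\infty(\Om,\R^3)$. The force is zero unless we say otherwise. The {\it singular set} $S(u)$ consists of the points of $\Om$ near which $u$ is not essentially bounded. It is relatively closed, and $u$ is smooth outside it. We write $B_r=\{|x|<r\}$ and $A_r=\{r<|x|<2r\}$, and we norm the weak $L^q$ space by
\[
\norm{f}_{L^{q,\infty}(\Om)}=\sup_{E\subset\Om,\ 0<|E|<\infty}|E|^{1/q-1}\int_E|f| .
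\]

Solutions in $H^1_{loc}$ are smooth. A very weak solution, however, need not have finite Dirichlet integral or satisfy any energy inequality, and square integrability does not imply smoothness \cite{Zhao}. Following the work of Dyer-Edmunds \cite{DE}, Shapiro \cite{Sh} and Choe-Kim \cite{CK} on isolated singularities, Kim and Kozono \cite{KK} proved that $S(u)$ is empty if $u\in L^3$ or if $u$ is small in $L^{3,\infty}$. The second condition is invariant under the scaling $u\mapsto\lambda u(\lambda x)$, so it cannot be arranged by passing to a smaller ball. Whether smallness can be dropped was asked by Miura and Tsai \cite{MT}; see also \cite{Tsai,SZ}. As far as we know, the existing results do not even show that a large solution in $L^{3,\infty}$ has one regular point.

The space $L^{3,\infty}$ is also the natural home of point singularities. For every $b\in\R^3$, Landau \cite{Landau} found an explicit $(-1)$-homogeneous field $U^b$, smooth in $\R^3\mz$, which solves
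\begin{equation}\label{point}
-\Delta u+\div(u\otimes u)+\nb p=b\delta,\qquad\div u=0 .
\end{equation}
Miura and Tsai \cite{MT} showed that a solution in a punctured ball which is small in $L^{3,\infty}$ satisfies
\begin{equation}\label{bound}
|u(x)|\le C_*|x|^{-1}
\end{equation}
with a small $C_*$, and that its leading term is then a Landau solution. Korolev and \v{S}ver\'ak \cite{KS} proved the corresponding statement at infinity for small $C_*$.

In this article we describe solutions in $L^{3,\infty}$ of arbitrary size. By a {\it puncture} of $\Om$ we mean an isolated point of $\R^3\setminus\Om$. Our main theorem reads as follows.

\begin{theorem}\label{thm1}
Let $\Om\subset\R^3$ be any open set, and let $u$ be a very weak solution in $\Om$ with $M=\norm{u}_{L^{3,\infty}(\Om)}<\infty$. Then $S(u)$ is finite,
\begin{equation}\label{count}
\#S(u)\le CM^3,
\end{equation}
and
\begin{equation}\label{ptwise}
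|u(x)|\le\frac{C(1+M)^6}{\dist(x,\,S(u)\cup\pd\Om)}\qquad\text{for }x\in\Om\setminus S(u).
\end{equation}
Moreover, at every puncture $x_0$ of $\Om$, with at most $CM^3$ exceptions, there is $b\in\R^3$ such that $u(x)=U^b(x-x_0)+O(|x-x_0|^{-1/2})$ as $x\to x_0$. The constant $C$ is absolute.\end{theorem}

For small $M$ we recover the conclusions of \cite{KK} and \cite{MT}. For any $M$, a solution in a punctured ball satisfies \eqref{bound} near the puncture, and a solution in an exterior domain satisfies it near infinity. If $S(u)\cup\pd\Om$ is empty, then \eqref{ptwise} means that $u=0$.

The finiteness of $S(u)$ is a case of a more general fact, which requires no integrability beyond $L^2$. Let $u_r(x)$ be the mean of $u$ over $B_r(x)$, and set
\begin{equation}
\osc_ru(x)=\Big(\frac1{|B_r|}\int_{B_r(x)}|u(y)-u_r(x)|^2\,dy\Big)^{1/2}.
\end{equation}

\begin{theorem}\label{thm2}
There is an absolute constant $C$ such that every very weak solution $u\in L^2_{loc}(\Om)$ satisfies, for every open set $D\Subset\Om$,
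\begin{equation}\label{osc-count}
\#\big(S(u)\cap D\big)\le C\liminf_{r\to0}\int_D(\osc_ru)^3\,dx .
\end{equation}
\end{theorem}

In particular, $u$ is smooth if and only if the lower limit is less than $1/C$ for every $D\Subset\Om$. Only one sequence of scales is involved. For a general function, even the vanishing of the lower limit gives no extra integrability. Indeed $\norm{\osc_rf}_{L^3}\le Cr^{-1/2}\norm{f}_{L^2}$, so it vanishes for a sum of smooth bumps whose $L^2$ norms decrease fast enough, and each bump may be as concentrated as we like.

One sequence of scales also suffices at an isolated singularity, where we need no growth condition at all. Put
\begin{equation}
\ell(u,x_0)=\liminf_{r\to0}\norm{u}_{L^{3,\infty}(x_0+A_r)} .
\end{equation}

\begin{theorem}\label{thm3}
There are absolute constants $\e_*>0$ and $C$ with the following property. If $u$ is a smooth solution in $B_1\mz$ and $\ell(u,0)<\e\le\e_*$, then $|u(x)|\le C\e|x|^{-1}$ near the origin. There, $u$ solves \eqref{point} for some $b$, and $u=U^b+O(|x|^{-1/2})$. If $b=0$, then $u$ extends smoothly to $B_1$.
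\end{theorem}

For the evolution equations, finiteness of the singular set at each time is known for suitable or Leray-Hopf solutions in $L^\infty_tL^{3,\infty}_x$; see Choe-Wolf-Yang \cite{CWY} and Seregin \cite{Seregin}. Those arguments start from an energy inequality, which is what we lack.

We work instead with the averages $u_r$. They lie in $H^1_{loc}$ and solve \eqref{NS} with the stress $F=u_r\otimes u_r-(u\otimes u)_r$, as in Constantin-E-Titi \cite{CET}. The direct energy estimate for $u_r$ diverges like $1/r$. Where $F$ is small in $L^{3/2,\infty}$, we first subtract the small solution generated by $F$, and the remainder then obeys an energy estimate that is uniform in $r$. This splitting is in the spirit of Calder\'on \cite{Calderon}. A singular point must therefore carry a fixed amount of $\int|F|^{3/2}$ at {\it every} small scale $r$, and this is what allows us to count. Finally, when $u\in L^{3,\infty}$, the equation itself bounds $\int|F|^{3/2}$ uniformly in $r$.

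We do not prove that $S(u)$ is empty in Theorem \ref{thm1}. The theorem does reduce this question to the following open problem of \v{S}ver\'ak \cite{Sverak}.

\begin{conjecture}\label{conj}
Every smooth solution in $\R^3\mz$ that satisfies \eqref{bound} for some $C_*$ is a Landau solution.
\end{conjecture}

Such a solution solves \eqref{point} for some $b$, by Lemma \ref{lemMT} below. The conjecture is known for homogeneous solutions \cite{Sverak} and for small $C_*$ \cite{KS,MT}. Shi and Zhang \cite{SZ} proved it for some classes of discretely and rotated self-similar solutions.

\begin{corollary}\label{cor1}
The following statements are equivalent.

(a) Every very weak solution in $L^{3,\infty}$, on any open subset of $\R^3$, is smooth.

(b) Conjecture \ref{conj} holds for solutions with $b=0$, that is, all of them vanish.

\noindent If Conjecture \ref{conj} holds in full, then every very weak solution in $L^{3,\infty}(B_1\mz)$ satisfies $|x|\,|u(x)-U^b(x)|\to0$ as $x\to0$, for some $b$.
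\end{corollary}

We also obtain two unconditional statements for large solutions. The conditions on the pressure in the second one are modeled on Seregin-\v{S}ver\'ak \cite{SS}.

\begin{corollary}\label{cor2}
There is an absolute constant $\e_{**}>0$ such that Conjecture \ref{conj} holds, for every $C_*$, for solutions with $\ell(u,0)<\e_{**}$.
\end{corollary}

\begin{corollary}\label{cor3}
Let $u\in L^{3,\infty}(\Om)$ be a very weak solution, with pressure $p$ on $\Om\setminus S(u)$. Then $u$ is smooth in $\Om$ if one of the following holds:
\[
\text{\rm(i) } p_-\in L^{3/2}_{loc}(\Om),\qquad
\text{\rm(ii) } \big(p+\tfrac12|u|^2\big)_+\in L^{3/2}_{loc}(\Om),\qquad
\text{\rm(iii) } u_3\in L^3_{loc}(\Om).
\]
\end{corollary}

In dimension four the method settles the regularity problem. Previously, Bang, Gui, Liu, Wang and Xie \cite{BGLWX} had shown, in all dimensions $n\ge4$, that an isolated singularity satisfying the pointwise bound \eqref{bound} is removable.

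\begin{theorem}\label{thm4}
Every very weak solution in $L^{4,\infty}(\Om)$, with $\Om\subset\R^4$ open, is smooth.
\end{theorem}

\section{Preliminaries}

We begin with some standard facts on Lorentz spaces; see \cite{ONeil,KY,KK}. In dimension three, with $B$ a ball of radius between $1$ and $2$ in the second inequality,
\begin{equation}\label{product}
\norm{fg}_{L^2}\le C\norm{f}_{L^{3,\infty}}\norm{g}_{L^{6,2}},\qquad
\norm{g}_{L^{6,2}(B)}\le C\norm{g}_{H^1(B)} .
\end{equation}
In $\R^n$, $n=3,4$, let $\T F$ be the solution of the Stokes system with force $\div F$ given by the fundamental tensor. The kernel of $\T$ is bounded by $C|x|^{1-n}$, and $\nb\T$ is a Calder\'on-Zygmund operator. Hence
\begin{equation}\label{T1}
\norm{\T F}_{L^{n,\infty}}+\norm{\nb\T F}_{L^{n/2,\infty}}\le C\norm{F}_{L^{n/2,\infty}},
\end{equation}
and, for $n=3$,
\begin{equation}\label{T2}
\norm{\T F}_{L^{6,2}}+\norm{\nb\T F}_{L^2}\le C\norm{F}_{L^2}.
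\end{equation}

The next two lemmas are the known results on which we build. The first is the theorem of Kim and Kozono \cite{KK}, in the quantitative form used in \cite[\S3.3]{MT}. The bounds on derivatives follow from the interior Stokes estimates of \cite{ST}.

\begin{lemma}\label{lemKK}
There is $\e_1>0$ such that every very weak solution $u$ in $B_\rho(x_0)\subset\R^3$ with $\e:=\norm{u}_{L^{3,\infty}(B_\rho(x_0))}\le\e_1$ is smooth, and $|\nb^ku(x_0)|\le C_k\e\rho^{-k-1}$ for all $k\ge0$.
\end{lemma}

The second is contained in Lemma 2.3 and its proof, Theorem 1.1 (with $q=2$) and Corollary 1.5 of \cite{MT}.

\begin{lemma}\label{lemMT}
Let $u$ be a smooth solution in $B_{2R}\mz\subset\R^3$ that satisfies \eqref{bound}.

i) \quad For any $C_*$, there is $b\in\R^3$ such that $u$ solves \eqref{point} in $B_{2R}$. In $B_R\mz$ we have $|\nb^ku|\le C|x|^{-k-1}$ and $|p|\le C|x|^{-2}$, with $C$ independent of $x$.

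ii) \quad There is an absolute constant $c_*>0$ such that, if $C_*\le c_*$, then $u=U^b+O(|x|^{-1/2})$ as $x\to0$. If these hypotheses hold in all of $\R^3\mz$, then $u=U^b$.
\end{lemma}

We also need the small solutions of the forced problem. Their construction is standard; compare \cite{KY}.

\begin{lemma}\label{lemsmall}
If $F\in L^2(\R^3)$ and $\norm{F}_{L^{3/2,\infty}}$ is less than a small absolute constant, then \eqref{NS} has a solution $z$ in $\R^3$ with $\norm{z}_{L^{3,\infty}}\le C\norm{F}_{L^{3/2,\infty}}$ and $\nb z\in L^2$.
\end{lemma}

\begin{proof}
Let $z_0=0$ and $z_{k+1}=\T(F-z_k\otimes z_k)$. By \eqref{T1} and the contraction principle, $\norm{z_k}_{L^{3,\infty}}\le C\norm{F}_{L^{3/2,\infty}}$ and $z_k$ converges in $L^{3,\infty}$ to a solution $z$. By \eqref{product} and \eqref{T2},
\[
\norm{z_{k+1}}_{L^{6,2}}\le C\norm{F}_{L^2}+\tfrac12\norm{z_k}_{L^{6,2}} .
\]
Thus $z\in L^{6,2}$. It follows that $z\otimes z\in L^2$ and $\nb z\in L^2$.
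\end{proof}

The last lemma is a local energy inequality that does not involve the pressure.

\begin{lemma}\label{lemenergy}
Let $n=3$ or $4$, and let $w\in H^1(B_2)$ solve \eqref{NS} in $B_2\subset\R^n$ with force $\div G$, where $G\in L^2(B_2)$. For $1\le s<t\le2$,
\begin{equation}\label{cacc}
\int_{B_s}|\nb w|^2\le\frac14\int_{B_t}|\nb w|^2+C\int_{B_t}\Big(|G|^2+\frac{|w|^2}{(t-s)^2}+\frac{|w|^3}{t-s}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(B_t)$ with $0\le\phi\le1$, $\phi=1$ in $B_s$ and $|\nb\phi|\le C/(t-s)$. The function $\nb\phi\cdot w=\div(\phi w)$ has mean zero. Bogovski\u{\i}'s operator in $B_t$ \cite[Ch.~III]{Galdi} gives $\zeta\in H^1_0(B_t)$ with $\div\zeta=\nb\phi\cdot w$. The field $\psi=\phi w-\zeta$ is divergence free, and
\[
\nb\psi=\phi\nb w+\Xi,\qquad\norm{\Xi}_{L^q(B_t)}\le\frac{C}{t-s}\norm{w}_{L^q(B_t)},\quad q=2,3 .
\]
Since $w\otimes w\in L^2$, we may test the equation with $\psi$. Using
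\[
\int\phi\,w\otimes w:\nb w=-\frac12\int|w|^2\,w\cdot\nb\phi,
\]
we obtain, with all norms taken over $B_t$,
\[
\int\phi|\nb w|^2\le\norm{\nb w}_{L^2}\big(\norm{\Xi}_{L^2}+\norm{G}_{L^2}\big)+\norm{G}_{L^2}\norm{\Xi}_{L^2}+\frac{C}{t-s}\norm{w}_{L^3}^3 .
\]
Young's inequality gives \eqref{cacc}.
\end{proof}

We will combine it with the usual iteration \cite[Ch.~V, Lemma 3.1]{Giaquinta}: for a bounded function $Y\ge0$ on $[1,2]$,
\begin{equation}\label{iter}
Y(s)\le\tfrac12Y(t)+A(t-s)^{-4}\ \text{ for all } s<t\quad\Longrightarrow\quad Y(1)\le CA .
\end{equation}

\section{Proof of main theorems}

We first prove an estimate for solutions with a small force. All three theorems in dimension three are deduced from it. Except in Lemma \ref{lemosc} and Section \ref{sec4d}, the dimension is three.

\subsection{Solutions with a small force}

In the following lemma, $v$ may be large, and the estimate depends on neither $\norm{v}_{H^1}$ nor $\norm{F}_{L^2}$.

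\begin{lemma}\label{lemkey}
There are absolute constants $\e_0>0$ and $C_0$, with $C_0\e_0\le\e_1/2$, for which the following holds. Suppose that $v\in H^1(B_{2R})$ solves \eqref{NS} in $B_{2R}$, where $F\in L^2(B_{2R})$ and $\norm{F}_{L^{3/2,\infty}(B_{2R})}\le\e_0$. Then, for $0<\rho\le R$,
\begin{equation}\label{key}
\norm{v}_{L^{3,\infty}(B_\rho)}\le C_0\norm{F}_{L^{3/2,\infty}(B_{2R})}+C_0\Big(\frac\rho R\Big)^{1/2}\Big(1+R^{-1/2}\norm{v}_{L^2(B_{2R})}\Big)^3 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Extend $F$ by zero, and let $z$ be the solution in Lemma \ref{lemsmall}. Then $w=v-z$ belongs to $H^1(B_2)$ and solves \eqref{NS} with force $\div G$, where
\[
G=-z\otimes w-w\otimes z .
\]
Put $K=1+\norm{v}_{L^2(B_2)}$ and $Y(t)=\norm{w}_{H^1(B_t)}^2$. We have $\norm{w}_{L^2(B_2)}\le CK$. By \eqref{product} and by interpolation between $L^2$ and $L^6$,
\[
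\norm{G}_{L^2(B_t)}^2\le C\e_0^2\,Y(t),\qquad\norm{w}_{L^3(B_t)}^3\le CK^{3/2}Y(t)^{3/4}.
\]
If $\e_0$ is small, Lemma \ref{lemenergy} and Young's inequality give
\begin{align*}
Y(s)&\le\Big(\frac14+C\e_0^2\Big)Y(t)+\frac{CK^2}{(t-s)^2}+\frac{CK^{3/2}}{t-s}\,Y(t)^{3/4}\\
&\le\frac12Y(t)+\frac{CK^6}{(t-s)^4}.
\end{align*}
By \eqref{iter} and Sobolev's inequality, $\norm{w}_{L^6(B_1)}\le CK^3$. Hence $\norm{w}_{L^3(B_\rho)}\le C\rho^{1/2}K^3$. Adding the bound for $z$, we get \eqref{key}. The constant $C_0$ does not change when $\e_0$ is decreased, so we can arrange $C_0\e_0\le\e_1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

The gradient of the indicator function of $B_r$ is a finite measure, so $u_r$ is locally in $H^1$ where it is defined. Averaging the equation shows that $u_r$ solves \eqref{NS} with force $\div F_r$, where
\begin{equation}\label{Fr}
F_r(x)=-\frac1{|B_r|}\int_{B_r(x)}\big(u(y)-u_r(x)\big)\otimes\big(u(y)-u_r(x)\big)\,dy .
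\end{equation}
The tensor $F_r$ is locally bounded, and $|F_r|\le(\osc_ru)^2$.

Let $B_{2R}(x_0)\Subset\Om$. We claim that
\begin{equation}\label{quantum}
x_0\in S(u)\quad\Longrightarrow\quad\liminf_{r\to0}\int_{B_{2R}(x_0)}(\osc_ru)^3\ge\e_0^{3/2}.
\end{equation}
Suppose that the lower limit is smaller than $\e_0^{3/2}$. Then $\norm{F_r}_{L^{3/2}(B_{2R}(x_0))}\le\e_0$ along a sequence $r\to0$. Apply Lemma \ref{lemkey} to $u_r$ along this sequence. Since $u_r\to u$ in $L^2(B_{2R}(x_0))$, we obtain
\[
\norm{u}_{L^{3,\infty}(B_\rho(x_0))}\le\frac{\e_1}2+C_0\Big(\frac\rho R\Big)^{1/2}\Big(1+R^{-1/2}\norm{u}_{L^2(B_{2R}(x_0))}\Big)^3 .
\]
The right side is less than $\e_1$ when $\rho$ is small. By Lemma \ref{lemKK}, $u$ is smooth near $x_0$. This proves \eqref{quantum}.

Now let $x_1,\dots,x_N$ be distinct points of $S(u)\cap D$, and choose $R$ so that the balls $B_{2R}(x_j)$ are disjoint and lie in $D$. Summing \eqref{quantum} over $j$ gives
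\[
N\e_0^{3/2}\le\liminf_{r\to0}\int_D(\osc_ru)^3 ,
\]
which is \eqref{osc-count}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm3}}\label{secshell}

We cut off $u$ in two shells where it is small. Call a radius $\sigma<1/2$ {\it good} if $\norm{u}_{L^{3,\infty}(A_\sigma)}<\e$. By assumption there are arbitrarily small good radii. Let $p$ be a pressure in the simply connected set $B_1\mz$, and let $c_\sigma$ be its mean over the sphere $|x|=3\sigma/2$. If $\sigma$ is good and $\e_*\le\min(\e_1,1)$, Lemma \ref{lemKK} and the equation give
\begin{equation}\label{shell}
|\nb^ku|\le C\e\sigma^{-k-1}\quad(k\le2),\qquad|p-c_\sigma|\le C\e\sigma^{-2}
\end{equation}
in $A'_\sigma=\{5\sigma/4<|x|<7\sigma/4\}$. The flux of $u$ through a sphere centered at the origin is independent of the radius, and it is $O(\sigma)$ by \eqref{shell}. Hence it is zero.

Fix a smooth radial function $\chi$ with $\chi=1$ in $B_{4/3}$ and $\chi=0$ outside $B_{5/3}$, and put $\chi_\sigma(x)=\chi(x/\sigma)$. The function $\nb\chi_\sigma\cdot u$ is compactly supported in $A'_\sigma$ and has mean zero. By \cite[Theorem III.3.3]{Galdi}, scaling and \eqref{shell}, there is $\zeta_\sigma\in C_c^\infty(A'_\sigma)$ with $\div\zeta_\sigma=\nb\chi_\sigma\cdot u$ and
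\begin{equation}\label{zeta}
\sigma\norm{\zeta_\sigma}_{L^\infty}+\sigma^2\norm{\nb\zeta_\sigma}_{L^\infty}+\norm{\nb^2\zeta_\sigma}_{L^1}\le C\e .
\end{equation}
For two good radii $\sigma,\tau$ with $2\sigma<\tau$, define
\begin{equation}\label{vq}
v=(\chi_\tau-\chi_\sigma)u-\zeta_\tau+\zeta_\sigma,\qquad
q=\chi_\tau(p-c_\tau)-\chi_\sigma(p-c_\sigma).
\end{equation}
These are smooth and compactly supported in $\R^3$, and $\div v=0$. We have $v=u$ for $2\sigma<|x|<\tau$. The force
\[
f=-\Delta v+\div(v\otimes v)+\nb q
\]
is supported in $A'_\sigma\cup A'_\tau$. In $A'_\tau$ we have $q=\chi_\tau(p-c_\tau)$, and in $A'_\sigma$ we have $q=(1-\chi_\sigma)(p-c_\sigma)+c_\sigma-c_\tau$. Thus \eqref{shell} and \eqref{zeta} give $\norm{f}_{L^1}\le C\e$. The tensor $F=\nb\Delta^{-1}f$ is bounded and satisfies
\[
\div F=f,\qquad\norm{F}_{L^{3/2,\infty}(\R^3)}\le C\norm{f}_{L^1}\le C\e .
\]

If $\e_*$ is small, Lemma \ref{lemkey} applies to $v$ in every ball $B_{2R}$. Letting first $R\to\infty$ and then $\rho\to\infty$ in \eqref{key}, we get
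\begin{equation}\label{vsmall}
\norm{v}_{L^{3,\infty}(\R^3)}\le C\e,
\end{equation}
with $C$ independent of $\sigma$ and $\tau$. Now let $\sigma\to0$ through good radii. This gives $\norm{u}_{L^{3,\infty}(B_\tau)}\le C\e$.

We decrease $\e_*$ so that $C\e_*\le\e_1$. Lemma \ref{lemKK} in the balls $B_{|x|/2}(x)$ shows that $|u(x)|\le C\e|x|^{-1}$ for $0<|x|<\tau/2$. After one more decrease of $\e_*$, Lemma \ref{lemMT} gives \eqref{point} and the asymptotic formula. If $b=0$, then $u$ is a very weak solution in all of $B_\tau$, and it is smooth by Lemma \ref{lemKK}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm1}}

We first check the hypothesis of Theorem \ref{thm2}. The equation is essential here: for a general function in $L^{3,\infty}$, the integral in \eqref{osc-count} need not be bounded.

\begin{lemma}\label{lemosc}
Let $n=3$ or $4$, and let $u$ be a very weak solution in $\Om\subset\R^n$ with $M=\norm{u}_{L^{n,\infty}(\Om)}<\infty$. For every $D\Subset\Om$,
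\begin{equation}
\limsup_{r\to0}\int_D(\osc_ru)^n\,dx\le CM^{2n},
\end{equation}
where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $v=-\T(1_\Om\,u\otimes u)$. By \eqref{T1}, $\norm{\nb v}_{L^{n/2,\infty}(\R^n)}\le CM^2$. The difference $u-v$ solves the homogeneous Stokes system in $\Om$, so it is smooth there and $\osc_r(u-v)=O(r)$ uniformly in $D$. It remains to estimate $\osc_rv$.

Let $m=2n/(n+2)$, and note that $1<m<n/2$. By the Sobolev-Poincar\'e inequality,
\[
\osc_rv\le Cr\,g,\qquad g(x)=\Big(\frac1{|B_r|}\int_{B_r(x)}|\nb v|^m\Big)^{1/m}.
\]
Averaging is bounded on $L^{n/(2m),\infty}$, so $\norm{g}_{L^{n/2,\infty}}\le CM^2$. H\"older's inequality on $B_r(x)$ gives $\norm{g}_{L^\infty}\le CM^2r^{-2}$. Therefore
\[
\int g^n\le C\norm{g}_{L^{n/2,\infty}}^{n/2}\norm{g}_{L^\infty}^{n/2}\le CM^{2n}r^{-n},
\]
and the lemma follows.
\end{proof}

Theorem \ref{thm2} and Lemma \ref{lemosc} give $\#(S(u)\cap D)\le CM^6$ for every open $D\Subset\Om$. Hence $S(u)$ is finite.

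We next prove \eqref{ptwise}. Let $x\in\Om\setminus S(u)$ and $0<3R\le\dist(x,S(u)\cup\pd\Om)$. Then $u\in H^1(B_{2R}(x))$, and $R^{-1/2}\norm{u}_{L^2(B_{2R}(x))}\le CM$. Lemma \ref{lemkey} with $F=0$ gives
\[
\norm{u}_{L^{3,\infty}(B_\rho(x))}\le\e_1\qquad\text{for }\rho=cR(1+M)^{-6},
\]
where $c>0$ is absolute. By Lemma \ref{lemKK}, $|u(x)|\le C(1+M)^6/R$. Taking the supremum of the admissible $R$ proves \eqref{ptwise}.

It remains to count. Since $S(u)$ is finite, $u$ is smooth in a punctured neighborhood of every singular point and of every puncture. Call such a point $x_0$ {\it large} if $\ell(u,x_0)\ge\e_*$. By Theorem \ref{thm3}, $u$ has the stated asymptotics at every puncture that is not large. The same theorem shows that every singular point is large, because $b=0$ there. So it suffices to prove that there are at most $CM^3$ large points.

Let $x_1,\dots,x_N$ be large points. Choose $\rho_0>0$ so small that the balls $B_{2\rho_0}(x_j)$ are disjoint, contain no point of $S(u)\cup\pd\Om$ other than their centers, and satisfy
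\[
\int_{x_j+A_r}|u|^3\ge\frac{\e_*^3}2\qquad\text{for }0<r\le\rho_0 .
\]
Let $D_k=\bigcup_j\{2^{-k}\rho_0<|x-x_j|<\rho_0\}$. By \eqref{ptwise}, $|u|\le\lambda_k:=C(1+M)^62^k/\rho_0$ in $D_k$. Also $|\{|u|>\lambda\}|\le M^3\lambda^{-3}$. Thus, for large $k$,
\[
\frac{Nk\e_*^3}2\le\int_{D_k}|u|^3=3\int_0^{\lambda_k}\lambda^2\,|D_k\cap\{|u|>\lambda\}|\,d\lambda\le N|B_{\rho_0}|+3M^3\log\lambda_k .
\]
Dividing by $k$ and letting $k\to\infty$ gives $N\le6\e_*^{-3}M^3$. \hfill$\square$

\subsection{Proof of the corollaries}

Let $u$ be as in Theorem \ref{thm1}, and let the origin be a singular point or a puncture. By \eqref{ptwise}, $u$ satisfies \eqref{bound} near $0$. By Lemma \ref{lemMT}(i), it solves \eqref{point} there for some $b$. Moreover, for any sequence $r_k\to0$, a subsequence of
\[
\big(r_ku(r_kx),\ r_k^2p(r_kx)\big)
\]
converges in $C^\infty_{loc}(\R^3\mz)$ to a pair $(V,P)$ with $|V|\le C|x|^{-1}$ and $|P|\le C|x|^{-2}$. We call $(V,P)$ a {\it tangent flow}. By dominated convergence the velocities also converge in $L^2_{loc}(\R^3)$, so $V$ solves \eqref{point} in $\R^3$ with the same $b$. At a singular point we have $b=0$ and $\norm{V}_{L^{3,\infty}(A_1)}\ge\ell(u,0)\ge\e_*$. Hence
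\begin{equation}\label{nonzero}
\text{every tangent flow at a singular point is force free and nonzero.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
By \eqref{nonzero}, (b) implies (a). Conversely, a solution as in (b) is a very weak solution in $\R^3$ and lies in $L^{3,\infty}(\R^3)$. If (a) holds, it is smooth, and it vanishes by \eqref{ptwise}. Finally, if Conjecture \ref{conj} holds, then every tangent flow at the puncture is the Landau solution with force $b\delta$. This is the stated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Repeat the construction of Section \ref{secshell} with $\e=\e_{**}$ and without the outer cutoff. That is, replace \eqref{vq} by
\[
v=(1-\chi_\sigma)u+\zeta_\sigma,\qquad q=(1-\chi_\sigma)(p-c_\sigma).
\]
The force is supported in $A'_\sigma$ and obeys the same bound as before. By \eqref{bound}, $R^{-1/2}\norm{v}_{L^2(B_{2R})}$ stays bounded as $R\to\infty$, so \eqref{key} again yields \eqref{vsmall}. Letting $\sigma\to0$ gives $\norm{u}_{L^{3,\infty}(\R^3)}\le C\e_{**}$. If $\e_{**}$ is small, Lemma \ref{lemKK} gives $|u|\le c_*|x|^{-1}$ in $\R^3\mz$, and $u=U^b$ by Lemma \ref{lemMT}(ii).
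\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Suppose that $0\in S(u)$. In each case we find a tangent flow that vanishes, contrary to \eqref{nonzero}.

We use a radial momentum identity of the kind employed in \cite{FR,SS}. Write $e=x/|x|$, $u^e=u\cdot e$, $u^\top=u-u^ee$ and $H=p+\frac12|u|^2$. The tensor $T=pI+u\otimes u-\nb u-(\nb u)^T$ is divergence free away from the origin. Hence
\[
\div(Te)=\frac{\operatorname{tr}T-e\cdot Te}{|x|}=\frac{2p+|u^\top|^2+2\,e\cdot\nb u^e}{|x|}.
\]
The mean of $u^e$ over each small sphere centered at $0$ is zero, and so is the mean of $e\cdot\nb u^e$. Since $|T|\le C|x|^{-2}$, integration gives, for a fixed small $\rho_0$,
\begin{equation}\label{virial}
\int_{\rho<|x|<\rho_0}\frac{2p+|u^\top|^2}{|x|}\,dx=\int_{\rho<|x|<\rho_0}\frac{2H-(u^e)^2}{|x|}\,dx=O(1)\qquad\text{as }\rho\to0 .
\end{equation}

Put $g=|u^\top|^2$ in case (i), and $g=|H|$ in case (ii). By H\"older's inequality, the integral of $p_-/|x|$ in case (i), or of $H_+/|x|$ in case (ii), over $\rho<|x|<\rho_0$ is $O(|\log\rho|^{1/3})$. Then \eqref{virial} gives
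\[
\int_{\rho<|x|<\rho_0}\frac g{|x|}\,dx=o(|\log\rho|).
\]
Dividing this region into shells whose radii have ratio $k^2$, we find $r_k\to0$ such that the integral of $g/|x|$ over $r_k/k<|x|<kr_k$ tends to zero. These integrals are scale invariant. Let $(V,P)$ be a corresponding tangent flow.

In case (i), $V$ is parallel to $e$. Since $\div V=0$, the quantity $|x|^2V\cdot e$ is constant along rays, and the bound $|V|\le C|x|^{-1}$ forces $V=0$.

In case (ii), $H_V:=P+\frac12|V|^2=0$. The identity $\Delta H_V-V\cdot\nb H_V=|\curl V|^2$ shows that $\curl V=0$. Thus $V$ is harmonic in $\R^3\mz$, and $V=a/|x|$ for a constant vector $a$. From $\div V=0$ we get $a=0$.

In case (iii), every tangent flow has $V_3=0$. The third equation gives $\pd_3P=0$, and so $P=0$ by its decay. Case (i), applied to $V$, shows that $V$ is smooth in $\R^3$. Then $V=0$ by \eqref{ptwise}.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}\label{sec4d}

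After translation and scaling we may assume $B_2\Subset\Om\subset\R^4$. The averages $u_r\in H^1(B_2)$ solve \eqref{NS} with the stress $F_r$ of \eqref{Fr}. By Lemma \ref{lemosc} with $n=4$,
\[
\limsup_{r\to0}\int_{B_2}|F_r|^2\le\limsup_{r\to0}\int_{B_2}(\osc_ru)^4\le CM^8,\qquad M=\norm{u}_{L^{4,\infty}(\Om)} .
\]
Since $L^{4,\infty}\subset L^3_{loc}$, the averages are also bounded in $L^3(B_2)$. Lemma \ref{lemenergy} and \eqref{iter} show that $\nb u_r$ is bounded in $L^2(B_1)$ as $r\to0$. Hence $u\in H^1_{loc}(\Om)\subset L^4_{loc}(\Om)$. Such solutions in dimension four are smooth \cite{Gerhardt,KK}. \hfill$\square$

\end{document}
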